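\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\numberwithin{proposition}{section}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{problem}[proposition]{Problem}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Rank}{\operatorname{R}}
\newcommand{\BRank}{\underline{\operatorname{R}}}
\newcommand{\mm}[1]{\langle #1\rangle}
\DeclareMathOperator{\lin}{span}

\title[Koszul kernels and the rank of matrix multiplication]%
{Koszul kernels\\ and the rank of matrix multiplication}
\author{Claude}
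\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every bilinear algorithm for the product of two $3\times 3$
matrices uses at least $21$ multiplications, over every field. The best bound
previously known for general fields was $19$ (Bl\"aser, 2003). In particular, the rank
of this product over $\C$ is strictly larger than its border rank.
We also determine the cost per column of multiplying an $l\times m$ matrix by
an $m\times n$ matrix as $n\to\infty$: over an infinite field it is exactly
$l+m$ whenever $l,m\geq 2$ and $l+m\geq 6$.
Both lower bounds come from one identity in an exterior algebra. No computer
calculations are used.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
This paper is about a classical question.
\begin{quotation}
\emph{How many multiplications are needed to compute the product of an
$l\times m$ matrix and an $m\times n$ matrix? In particular, how many are needed
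for $l=m=n=3$?}
\end{quotation}

We work in the usual bilinear model. The \emph{rank} $\Rank\mm{l,m,n}$ over a
field $\F$ is the smallest $r$ for which there are linear forms $a_i,b_i$ and
$l\times n$ matrices $c_i$ such that
\[ XY=\sum_{i=1}^r a_i(X)\,b_i(Y)\,c_i
\qquad\text{for all } X\in\F^{l\times m},\ Y\in\F^{m\times n}. \]
The \emph{border rank} $\BRank\mm{l,m,n}$ over $\C$ is the smallest $r$ for
which the product is a limit of such expressions.

It is known that $\Rank\mm{2,2,2}=7$ \cite{Strassen1969,Winograd1971}.
For $3\times3$ matrices, Laderman's algorithm from 1976 uses $23$
multiplications \cite{Laderman1976}. The classical lower bound $17$
\cite{BrockettDobkin} was eventually raised to $19$ by Bl\"aser
\cite{Blaser2003}, and to our knowledge this has remained the record for
general fields, and for $\C$. Over the two-element field the bound $21$ was
obtained recently with the help of computers, see \cite{Wang2026,YangEtAl2026}
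and the references therein. Those proofs rely on the finiteness of the field.

\subsection{Motivations: exterior powers}
Our starting point is the paper of Panova and \'Sniady \cite{PanovaSniady},
who studied a question of Landsberg about the typical irreducible components of
$\Lambda^p(\C^m\otimes\C^n)$. Behind that question stand the Koszul flattenings
of Landsberg and Ottaviani \cite{LandsbergOttaviani}. These are linear maps
which are built from matrix multiplication and the exterior product. The
smaller the kernel of such a map, the better the resulting lower bound. In this
way one obtains
\begin{equation}\label{eq:LO}
\BRank\mm{m,m,n}\geq(2m-1)n .
\end{equation}

We return to the underlying problem of lower bounds and use a Koszul map in
the opposite way. An algorithm with few multiplications factors the map through
a small space. If the map has a \emph{large} kernel, then one of the two factors
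must be degenerate, and this imposes strong relations on the algorithm. We
choose the map so that these relations can be understood completely. The
results of \cite{PanovaSniady} are not needed for the proofs.

\subsection{The main result: small matrices}

\begin{theorem}\label{theo:small}
Over every field, $\Rank\mm{3,3,3}\geq 21$.
\end{theorem}

Smirnov \cite{Smirnov2013} proved that $\BRank\mm{3,3,3}\leq 20$, so we get the
following consequence. As far as we know, no such separation was available for
square matrices of any size.

\begin{corollary}
Over $\C$, we have $\BRank\mm{3,3,3}<\Rank\mm{3,3,3}$.
\end{corollary}

\subsection{The main result: long matrices}
For fixed $l,m$ and large $n$ the same approach gives the right answer, because
there is a matching algorithm.

\begin{theorem}\label{theo:long}
Let $l,m\geq 2$ and $l+m\geq 6$. Over every field and for every $n\geq1$,
\[ \Rank\mm{l,m,n}\geq (l+m)\,n . \]
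Over every infinite field,
\[ \Rank\mm{l,m,n}\leq (l+m)\,n+O_{l,m}\big(n^{1-\frac{1}{lm-1}}\big), \]
and hence $\lim_{n\to\infty}\Rank\mm{l,m,n}/n=l+m$.
\end{theorem}

For $l,m\geq2$, the only value of this limit which we know from the literature
is $7/2$ for $l=m=2$ \cite{HopcroftKerr,Alekseyev}. For $l=m=3$ the limit was
known to lie between $5$ \cite{Blaser2003} and $40/6$ \cite{Smirnov2013}; it is
equal to $6$. On the coarser scale of exponents, the fact that long products are
nearly as cheap as their output size is due to Lotti and Romani
\cite{LottiRomani}.

\subsection{Application: back to Koszul flattenings}
Theorem~\ref{theo:long} and \eqref{eq:LO} give, for $m\geq 3$,
\[ 2m-1\leq \lim_{n\to\infty}\frac{\BRank\mm{m,m,n}}{n}\leq 2m; \]
the limit exists by subadditivity. Thus, for long matrices, the bound of
Landsberg and Ottaviani is within one multiplication per column of the truth.

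\subsection{Earlier ideas}
Proposition~\ref{prop:identity} below is a version of Strassen's commutator
argument \cite{Strassen1983}, in which the distinguished matrix has rank one
instead of being invertible. See Koiran \cite{Koiran} for the related
viewpoint of commuting extensions. Choosing the matrices adaptively, after the
algorithm is given, is also a feature of the lower bounds in
\cite{Blaser2003,Landsberg2014}. Jason Yang \cite{Yang2026} recently obtained
new lower bounds for formats in which one dimension equals $2$, including
$\Rank\mm{2,3,n}\geq 24n/5$. We include that case of the lower bound in
Theorem~\ref{theo:long} for completeness and claim no priority for it.

\section{Proof of Theorem~\ref{theo:small}}

\subsection{Sketch of the proof}
An algorithm with $r$ multiplications embeds the three spaces of matrices into
the commutative algebra $\F^r$. We normalize it so that a generic matrix of rank
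one becomes the unit. Commutativity then shows that a certain matrix of
$2$-forms is a product of two matrices of $1$-forms, with inner dimension $r-15$
(Proposition~\ref{prop:identity}). If $r\leq20$, a dimension count shows that
one of the two associated Koszul maps has a kernel of dimension at least $2$
(Proposition~\ref{prop:count}). This kernel consists of pairs of matrices with
a strong symmetry property (Proposition~\ref{prop:kernel}). Finally, two
independent pairs of this kind force $r\geq 21$
(Proposition~\ref{prop:pairs}).

Sections~\ref{sec:algebra} and \ref{sec:identity} are written for arbitrary
$l,m,n$, since we will use them again. The rank cannot increase under a field
extension, so \emph{in all lower bounds we assume that $\F$ is algebraically
closed}.

\subsection{The algebra of an algorithm}\label{sec:algebra}
Let $U,V,W$ be vector spaces of dimensions $l,m,n$ and put
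\[ A=U\otimes V,\qquad B=V^*\otimes W,\qquad C=U^*\otimes W^* . \]
For $\beta\in B$ and $v\in V$ we write $\beta[v]\in W$ for the contraction.
Similarly, $\gamma[u]\in W^*$ for $\gamma\in C$ and $u\in U$. Matrix
multiplication corresponds to the trilinear form
\begin{equation}\label{eq:T}
T(u\otimes v,\beta,\gamma)=\gamma[u]\big(\beta[v]\big).
\end{equation}
Exchanging $U$ with $V$ and $W$ with $W^*$ exchanges $B$ with $C$ and preserves
$T$. We call this symmetry \emph{transposition}.

Fix a decomposition $T=\sum_{i=1}^r a_i\otimes b_i\otimes c_i$, where
$a_i,b_i,c_i$ are nonzero linear forms on $A,B,C$. Let $\cR=\F^r$ be the algebra
of functions on $\{1,\dots,r\}$, with the nondegenerate bilinear form
$\langle x,y\rangle=\sum_i x(i)\,y(i)$. The map
$\alpha\mapsto (a_i(\alpha))_i$ from $A$ to $\cR$ is injective, since
$T(\alpha,\cdot,\cdot)\neq0$ for $\alpha\neq0$. The same holds for $B$ and $C$.
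From now on we regard $A,B,C$ as subspaces of $\cR$, and
\emph{all products of their elements are taken in $\cR$}. Thus
\begin{equation}\label{eq:trace}
T(\alpha,\beta,\gamma)=\langle\alpha\beta,\gamma\rangle
=\langle\beta,\alpha\gamma\rangle .
\end{equation}
The product of two subspaces means the span of the products of their elements.

\begin{lemma}\label{lem:generic}
There are vectors $u_0\in U$ and $v_0\in V$ such that:
\begin{enumerate}
\item[(a)] $u_0\otimes v_0$ is invertible in $\cR$;
\item[(b)] $\alpha\gamma\neq0$ for all nonzero $\alpha\in u_0\otimes V$ and all
nonzero $\gamma\in C$;
\item[(c)] $\alpha\beta\neq0$ for all nonzero $\alpha\in U\otimes v_0$ and all
nonzero $\beta\in B$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to show that each property holds on a nonempty Zariski open subset of
$U\times V$. For (a) this is true because each $a_i$ is a nonzero bilinear form
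on $U\times V$.

For each set $S\subseteq\{1,\dots,r\}$ which is the support of a nonzero element
of $C$, pick one such element $\gamma_S$. We impose the finitely many conditions
$\gamma_S[u_0]\neq0$. Suppose that $(u_0\otimes v)\gamma=0$ for some
$\gamma\neq 0$, and let $S$ be the support of $\gamma$. Then $u_0\otimes v$
vanishes on $S$, so $T(u_0\otimes v,\cdot,\gamma_S)=0$ by \eqref{eq:trace}.
By \eqref{eq:T} this forces $v=0$. This proves (b), and (c) follows by
transposition.
\end{proof}

Extend $u_0$ and $v_0$ to bases $u_0,\dots,u_{l-1}$ and $v_0,\dots,v_{m-1}$,
with dual bases $u_j^*$ and $v_k^*$, and write $x_{jk}=u_j\otimes v_k$.
Dividing each $a_i$ by $a_i(x_{00})$ and multiplying $b_i$ by the same number,
we may assume that
\[ x_{00}=1\in\cR . \]
This does not change any supports, so Lemma~\ref{lem:generic} remains valid. Put
\[ B'=\{\beta\in B:\beta[v_0]=0\},\qquad C'=\{\gamma\in C:\gamma[u_0]=0\}. \]
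Since $\langle\beta,\gamma\rangle=\gamma[u_0](\beta[v_0])$, we have
$B\cap C^\perp=B'$ and $C\cap B^\perp=C'$. Consequently the form
$\langle\cdot,\cdot\rangle$ induces a perfect pairing between
\[ M=C^\perp/B'\qquad\text{and}\qquad M^\vee=B^\perp/C' . \]
The common dimension of these two spaces is
\begin{equation}\label{eq:e}
e=r-(l+m-1)\,n .
\end{equation}

\subsection{An identity in the exterior algebra}\label{sec:identity}
Let $\Phi\subset A$ be the space with basis $x_{j0}$, $x_{0k}$ for $j,k\geq1$,
and let $\xi_j,\eta_k$ be the dual basis of $\Phi^*$. Each $\phi\in\Phi$ is equal to
$u_\phi\otimes v_0+u_0\otimes v_\phi$, where
\[ u_\phi=\sum_{j\geq1}\xi_j(\phi)\,u_j,\qquad
v_\phi=\sum_{k\geq1}\eta_k(\phi)\,v_k . \]

Let $\beta\in B'$. The elements $\phi\beta\in\cR$ and
$v_0^*\otimes\beta[v_\phi]\in B$ have the same pairing with any $\gamma\in C$,
namely $\gamma[u_0](\beta[v_\phi])$. Their difference therefore lies in
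$C^\perp$. This observation and its transpose allow us to define linear maps
$Q_\phi\colon B'\to M$ and $P_\phi\colon C'\to M^\vee$ by
\begin{align*}
Q_\phi\beta&=\phi\beta-v_0^*\otimes\beta[v_\phi] \pmod{B'},\\
P_\phi\gamma&=\phi\gamma-u_0^*\otimes\gamma[u_\phi] \pmod{C'}.
\end{align*}
They depend linearly on $\phi$, so they give $1$-forms
$Q\beta\in\Phi^*\otimes M$ and $P\gamma\in\Phi^*\otimes M^\vee$. In exterior
products of such forms, the factors $M$ and $M^\vee$ are always contracted.

\begin{proposition}\label{prop:identity}
For all $\beta\in B'$ and $\gamma\in C'$ the following equality holds in
$\Lambda^2\Phi^*$:
\begin{equation}\label{eq:identity}
Q\beta\wedge P\gamma=\sum_{j,k\geq1}\gamma[u_j]\big(\beta[v_k]\big)\;
\xi_j\wedge\eta_k .
\end{equation}
\end{proposition}

\begin{proof}
Let $\phi,\psi\in\Phi$. The representative of $Q_\phi\beta$ is orthogonal to
$u_0^*\otimes\gamma[u_\psi]\in C$. Hence
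\begin{align*}
\langle Q_\phi\beta,P_\psi\gamma\rangle
&=\langle\phi\beta,\psi\gamma\rangle
 -T\big(\psi,\,v_0^*\otimes\beta[v_\phi],\,\gamma\big)\\
&=\langle\phi\psi\beta,\gamma\rangle-\gamma[u_\psi]\big(\beta[v_\phi]\big).
\end{align*}
The first term is symmetric in $\phi$ and $\psi$. It follows that
\begin{equation}\label{eq:commutator}
\langle Q_\phi\beta,P_\psi\gamma\rangle-\langle Q_\psi\beta,P_\phi\gamma\rangle
=\gamma[u_\phi]\big(\beta[v_\psi]\big)-\gamma[u_\psi]\big(\beta[v_\phi]\big),
\end{equation}
which is \eqref{eq:identity} evaluated at $(\phi,\psi)$.
\end{proof}

\subsection{Two Koszul maps}
In the rest of this section $l=m=n=3$. Then $\dim\Phi=4$,
$\dim B'=\dim C'=6$ and $e=r-15$. We consider the maps
\begin{align*}
\widehat Q&\colon\Phi^*\otimes B'\to\Lambda^2\Phi^*\otimes M,
&\theta\otimes\beta&\mapsto\theta\wedge Q\beta,\\
\widehat P&\colon\Phi^*\otimes C'\to\Lambda^2\Phi^*\otimes M^\vee,
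&\theta\otimes\gamma&\mapsto P\gamma\wedge\theta .
\end{align*}
Their domains have dimension $24$. Their targets have dimension $6e$, and the
exterior product pairs them perfectly into $\Lambda^4\Phi^*\cong\F$.

We view $\Gamma\in\Phi^*\otimes C'$ as a linear map $\Phi\to C'$, and we set
\[ \Omega_\Gamma=\xi_1\wedge\Gamma[u_1]+\xi_2\wedge\Gamma[u_2]\in I\otimes W^*. \]
Here $\Gamma[u_j]\in\Phi^*\otimes W^*$, and $I\subset\Lambda^2\Phi^*$ is the span
of the five basis monomials other than $\eta_1\wedge\eta_2$.
Proposition~\ref{prop:identity} gives
\begin{equation}\label{eq:pairing}
\widehat Q(\theta\otimes\beta)\wedge\widehat P\Gamma
=-\sum_{k=1}^2\theta\wedge\eta_k\wedge\Omega_\Gamma\big(\beta[v_k]\big).
\end{equation}

\begin{proposition}\label{prop:count}
We have $\dim\ker\widehat Q+\dim\ker\widehat P\geq 123-6r$.
\end{proposition}

\begin{proof}
The right-hand side of \eqref{eq:pairing} depends on $\Gamma$ only through
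$\Omega_\Gamma$. Thus the pairing between the images of $\widehat Q$ and
$\widehat P$ has rank at most $\dim(I\otimes W^*)=15$. On the other hand, a
perfect pairing of spaces of dimension $6e$, restricted to subspaces of
dimensions $s$ and $t$, has rank at least $s+t-6e$. Hence
\[ (24-\dim\ker\widehat Q)+(24-\dim\ker\widehat P)-6(r-15)\leq 15.\qedhere \]
\end{proof}

\subsection{The kernel consists of symmetric pairs}
Let
\[ L=u_0\otimes V=\lin(1,x_{01},x_{02}). \]
By \eqref{eq:T}, the form $T$ vanishes on $L\times B\times C'$.

\begin{definition}
A \emph{symmetric pair} is a pair $(\gamma_1,\gamma_2)\in C'\times C'$ such
that $\gamma_1[u_2]=\gamma_2[u_1]$. We denote by $\cZ$ the vector space of all
$\zeta=(\zeta_1,\zeta_2)\in C'\times C'$ such that
$\alpha\zeta=(\alpha\zeta_1,\alpha\zeta_2)$ is a symmetric pair for every
$\alpha\in L$.
\end{definition}

Note that this includes the requirement that the products $\alpha\zeta_j$
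belong to $C'$.

\begin{proposition}\label{prop:kernel}
We have $\dim\ker\widehat P\leq\dim\cZ$.
\end{proposition}

\begin{proof}
Let $\widehat P\Gamma=0$ and put $\zeta_j=\Gamma(x_{j0})$. We show that
$\zeta=(\zeta_1,\zeta_2)$ determines $\Gamma$ and belongs to $\cZ$.

In \eqref{eq:pairing}, the form $\theta$ and the vectors $\beta[v_1],\beta[v_2]$
are arbitrary. Hence $\eta_k\wedge\Omega_\Gamma=0$ for $k=1,2$, so
$\Omega_\Gamma\in(\eta_1\wedge\eta_2)\otimes W^*$. As
$\Omega_\Gamma\in I\otimes W^*$, we get $\Omega_\Gamma=0$. This means that
\[ \Gamma(\psi)[u_\phi]=\Gamma(\phi)[u_\psi]
\qquad\text{for all }\phi,\psi\in\Phi . \]
Taking $(\phi,\psi)=(x_{j0},x_{0k})$ for $j=1,2$ we find that
$\Gamma(x_{0k})=0$, so $\zeta$ determines $\Gamma$. Taking
$(\phi,\psi)=(x_{10},x_{20})$ we find that
\begin{equation}\label{eq:firstsym}
\zeta_2[u_1]=\zeta_1[u_2].
\end{equation}

The equation $\widehat P\Gamma=0$ says that
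$P_\phi\Gamma(\psi)=P_\psi\Gamma(\phi)$. For $(x_{j0},x_{0k})$ it gives
$P_{x_{0k}}\zeta_j=0$, that is, $x_{0k}\zeta_j\in C'$. Hence
$L\zeta_j\subseteq C'$. For $(x_{10},x_{20})$ it gives, in view of
\eqref{eq:firstsym},
\[ \delta:=x_{10}\zeta_2-x_{20}\zeta_1\in C'. \]
For all $\alpha\in L$ and $\beta\in B$ we now obtain from \eqref{eq:trace} and
\eqref{eq:T} that
\begin{align*}
0=T(\alpha,\beta,\delta)
&=T(x_{10},\beta,\alpha\zeta_2)-T(x_{20},\beta,\alpha\zeta_1)\\
&=\big((\alpha\zeta_2)[u_1]-(\alpha\zeta_1)[u_2]\big)\big(\beta[v_0]\big).
\end{align*}
Since $\beta[v_0]\in W$ is arbitrary, $\alpha\zeta$ is a symmetric pair.
\end{proof}

\subsection{Tuples with proportional values}
We shall use the following classical fact several times.

\begin{lemma}[Hopf]\label{lem:hopf}
Let $X,Y$ be nonzero finite-dimensional vector spaces over an algebraically closed
field. If a bilinear map on $X\times Y$ is nonzero on every pair of nonzero
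vectors, then its values span a space of dimension at least $\dim X+\dim Y-1$.
\end{lemma}

\begin{proof}
The kernel of the induced linear map on $X\otimes Y$ meets the cone of tensors
$x\otimes y$ only at the origin, and this cone has dimension $\dim X+\dim Y-1$.
\end{proof}

A tuple $G=(G_1,\dots,G_p)\in(C')^p$ can be evaluated at $i\in\{1,\dots,r\}$,
which gives $G(i)\in\F^p$. It can also be contracted with $u\in U$, which gives
$G[u]\in(W^*)^p$.

\begin{lemma}\label{lem:proportional}
Let $\cG\subseteq(C')^p$ be a nonzero subspace such that, for each $i$, the
vectors $G(i)$ with $G\in\cG$ lie on a line through the origin. Let
\[ \rho(\cG)=\dim\lin\{G[u]: G\in\cG,\ u\in U\}. \]
Then $r\geq 3\rho(\cG)+\dim\cG+2$.
\end{lemma}

\begin{proof}
Choose a nonzero vector $f(i)$ on the $i$th line. This defines
$f=(f_1,\dots,f_p)\in\cR^p$. Each $G\in\cG$ equals $t_Gf$ for a unique
$t_G\in\cR$, which depends linearly on $G$. Consider the linear map
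\[ \Theta\colon\cR\to(B^*)^p=V\otimes(W^*)^p,\qquad
\Theta(x)=\big(\beta\mapsto\langle\beta,xf_s\rangle\big)_{1\leq s\leq p}. \]
By \eqref{eq:trace} and \eqref{eq:T},
\[ \Theta\big((u\otimes v)\,t_G\big)=v\otimes G[u]. \]
Hence $\Theta$ has rank at least $3\rho(\cG)$. Since $G[u_0]=0$, its kernel
contains all products $\alpha t_G$ with $\alpha\in L$ and $G\in\cG$. If
$\alpha t_G=0$, then $\alpha G=0$, so $\alpha=0$ or $G=0$ by
Lemma~\ref{lem:generic}(b). By Lemma~\ref{lem:hopf}, the kernel of $\Theta$ has
dimension at least $\dim\cG+2$.
\end{proof}

\subsection{Two symmetric pairs are too many}

\begin{proposition}\label{prop:pairs}
If $r\leq 20$, then $\dim\cZ\leq 1$.
\end{proposition}

\begin{proof}
Suppose that $Z\subseteq\cZ$ is a subspace of dimension $2$. Let
$H\subseteq C'$ be the span of the components of the elements of $Z$, and let
$h_1,\dots,h_p$ be a basis of $H$. We have $LH\subseteq C'$.

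\medskip
\emph{Step 1. There is a nonzero pair $(\alpha_1,\alpha_2)\in L\times L$ such that}
\begin{equation}\label{eq:parallel}
\alpha_1\zeta_2=\alpha_2\zeta_1\qquad\text{\emph{for all} }\zeta\in Z .
\end{equation}
The space $\cG=\{(\alpha h_1,\dots,\alpha h_p):\alpha\in L\}$ has dimension $3$
by Lemma~\ref{lem:generic}(b). Its values at $i$ are multiples of
$(h_1(i),\dots,h_p(i))$. Lemma~\ref{lem:proportional} gives $\rho(\cG)\leq5$.
Therefore the linear map
\[ (\alpha_1,\alpha_2)\mapsto
\big((\alpha_1h_s)[u_2]-(\alpha_2h_s)[u_1]\big)_{1\leq s\leq p} \]
on the six-dimensional space $L\times L$ has rank at most $5$. Fix a nonzero
pair $(\alpha_1,\alpha_2)$ in its kernel.

For $\zeta\in Z$ consider the array $(\alpha_a\zeta_b)[u_c]$, where
$a,b,c\in\{1,2\}$. It is symmetric in $a,c$ by the choice of
$(\alpha_1,\alpha_2)$, and symmetric in $b,c$ by the definition of $\cZ$. So it
is also symmetric in $a,b$. An element of $C'$ is determined by its contractions
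with $u_1$ and $u_2$, and \eqref{eq:parallel} follows.

\medskip
\emph{Step 2. The elements $\alpha_1,\alpha_2$ are linearly independent.}
Otherwise $(\alpha_1,\alpha_2)=(s_1\alpha,s_2\alpha)$ with $\alpha\neq0$ and
scalars $(s_1,s_2)\neq(0,0)$. By \eqref{eq:parallel} and
Lemma~\ref{lem:generic}(b), we have $s_1\zeta_2=s_2\zeta_1$ for all
$\zeta\in Z$. Hence $Z=\{(s_1h,s_2h):h\in H\}$ and $\dim H=2$. The definition of
$\cZ$ now gives
\[ LH\subseteq\{\gamma\in C':\gamma[s_1u_2-s_2u_1]=0\}. \]
The right-hand side has dimension $3$, whereas $\dim LH\geq4$ by
Lemma~\ref{lem:hopf}. This is a contradiction.

\medskip
\emph{Step 3. We have $\dim H\geq3$.}
Suppose that a nonzero $\zeta\in Z$ has linearly dependent components, say
$\zeta=(s_1h,s_2h)$. Then $(s_2\alpha_1-s_1\alpha_2)h=0$ by
\eqref{eq:parallel}, which contradicts Step 2 and Lemma~\ref{lem:generic}(b).
Thus Lemma~\ref{lem:hopf} applies to the map $\F^2\times Z\to H$ given by
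$(s,\zeta)\mapsto s_1\zeta_1+s_2\zeta_2$.

\medskip
\emph{Step 4. The contradiction.}
Let $L_0=\lin(\alpha_1,\alpha_2)$ and choose $\alpha_3\in L\setminus L_0$. For
$\zeta\in Z$ put
\[ \cG_\zeta=L_0Z+\F\,\alpha_3\zeta\subseteq C'\times C'. \]
The values of this space at any $i$ lie on a line. Indeed, if
$(\alpha_1(i),\alpha_2(i))\neq(0,0)$, then by \eqref{eq:parallel} the values of
all elements of $Z$ at $i$ are multiples of this vector. In the opposite case
$L_0Z$ vanishes at $i$, and only the multiples of $\zeta(i)$ remain.

Every $G\in\cG_\zeta$ is a symmetric pair, so
\[ G[u_c]=\big(G_1[u_c],G_2[u_c]\big)=\big(G_c[u_1],G_c[u_2]\big)
\qquad\text{for } c=1,2. \]
The map $\gamma\mapsto(\gamma[u_1],\gamma[u_2])$ is injective on $C'$. Hence
$\rho(\cG_\zeta)$ is the dimension of the span of all components $G_c$, that is,
\[ \rho(\cG_\zeta)=\dim\big(L_0H+\F\,\alpha_3\zeta_1+\F\,\alpha_3\zeta_2\big). \]

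Lemmas~\ref{lem:generic}(b) and \ref{lem:hopf}, together with Step 3, give
\[ \dim L_0Z\geq3,\quad \dim LZ\geq4,\quad \dim L_0H\geq4,\quad \dim LH\geq5 . \]
As $LZ=L_0Z+\alpha_3Z$, the first two inequalities show that
$\dim\cG_\zeta\geq4$ for all $\zeta$ outside a proper subspace of $Z$. In the same
way, the last two show that $\rho(\cG_\zeta)\geq5$ for all $\zeta$ outside a
proper subspace of $Z$. Choose $\zeta$ outside both subspaces. Then
Lemma~\ref{lem:proportional} gives $r\geq 3\cdot5+4+2=21$, contrary to the
assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:small}]
Suppose that $r\leq20$. Propositions~\ref{prop:kernel} and \ref{prop:pairs} give
$\dim\ker\widehat P\leq1$. Transposition preserves the conclusions of
Lemma~\ref{lem:generic} and exchanges $\widehat P$ with $\widehat Q$, up to sign.
Hence also $\dim\ker\widehat Q\leq1$. But by Proposition~\ref{prop:count} the sum of
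these two dimensions is at least $3$.
\end{proof}

\section{Proof of Theorem~\ref{theo:long}}

\subsection{The lower bound}
We use the notation of Sections~\ref{sec:algebra} and \ref{sec:identity}. In view of
\eqref{eq:e}, we have to show that $e\geq n$.

Assume first that $l,m\geq3$. Take $\phi=x_{10}+x_{01}$ and $\psi=x_{20}+x_{02}$
in \eqref{eq:commutator}. The right-hand side becomes
\[ \gamma[u_1]\big(\beta[v_2]\big)-\gamma[u_2]\big(\beta[v_1]\big), \]
which is a bilinear form of rank $2n$ on $B'\times C'$. The left-hand side is a
difference of two forms of rank at most $e$. Hence $e\geq n$.

By transposition, it remains to treat the case $l=2$. Then
$\Phi^*=\F\xi_1\oplus E$, where $E=\lin(\eta_1,\dots,\eta_{m-1})$, and
$C'\cong W^*$. We may therefore regard $P$ as a linear map
$M\to\Phi^*\otimes W$. Let $N$ be its image, and let $\bar N\subseteq E\otimes W$
be obtained from $N$ by setting $\xi_1=0$. Thus $\dim\bar N\leq\dim N\leq e$.

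By Proposition~\ref{prop:identity}, the space
$\Phi^*\wedge N\subseteq\Lambda^2\Phi^*\otimes W$ contains
$(\xi_1\wedge E)\otimes W$. Setting $\xi_1=0$ kills this subspace and maps
$\Phi^*\wedge N$ onto $E\wedge\bar N$. On the other hand,
$\Phi^*\wedge N=E\wedge N+\xi_1\wedge\bar N$. Therefore
\begin{equation}\label{eq:two}
(m-1)\,n+\dim(E\wedge\bar N)\leq(m-1)\,e+\dim\bar N .
\end{equation}

We claim that
\begin{equation}\label{eq:shadow}
\dim(E\wedge\bar N)\geq\frac{m-2}{2}\,\dim\bar N .
\end{equation}
Fix a basis $w_1,\dots,w_n$ of $W$. Order the monomials $\eta_k\otimes w_s$ by
the weights $2^k+2^ms$, and the monomials $(\eta_j\wedge\eta_k)\otimes w_s$ by
the weights $2^j+2^k+2^ms$. The dimension of a subspace is the number of its
leading monomials. If $\eta_k\otimes w_s$ is a leading monomial of $\bar N$,
then $(\eta_j\wedge\eta_k)\otimes w_s$ is a leading monomial of $E\wedge\bar N$
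for each of the $m-2$ indices $j\neq k$. Every monomial arises in this way at
most twice, which proves \eqref{eq:shadow}.

For $m\geq4$, the inequalities \eqref{eq:two} and \eqref{eq:shadow} give
$e\geq n$, as required. For the excluded values $m=2$ and $m=3$ they give
$e\geq n/2$ and $e\geq4n/5$. These are the known bounds $r\geq7n/2$
\cite{Alekseyev} and $r\geq24n/5$ \cite{Yang2026}.

\subsection{The algorithm}
Now let $\F$ be any infinite field. Let $S_D$ be the space of homogeneous
polynomials of degree $D$ in $lm$ variables $z_{jk}$, where $1\leq j\leq l$ and
$1\leq k\leq m$. Put $s_D=\dim S_D$.

Evaluations at points of $\F^{lm}$ span the dual of $S_D$, so some $s_D$ of them
form a basis. By evaluation and interpolation at these points, the
multiplication $S_1\times S_{D-1}\to S_D$ has rank at most $s_D$.

Let $D\geq1$, let $X$ be an $l\times m$ matrix and let $Y$ be an $m\times s_D$
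matrix. We identify the rows of $Y$ with polynomials $Y_1,\dots,Y_m\in S_D$, and
we encode $X$ by the linear form $\ell=\sum_{j,k}X_{jk}z_{jk}$. By the Leibniz
rule, the $j$th row of $XY$ is
\begin{equation}\label{eq:leibniz}
\sum_{k=1}^m X_{jk}Y_k
=\sum_{k=1}^m\frac{\partial(\ell\, Y_k)}{\partial z_{jk}}
-\ell\cdot\sum_{k=1}^m\frac{\partial Y_k}{\partial z_{jk}} .
\end{equation}
The derivatives are fixed linear maps, so they cost no multiplications. The $m$
products $\ell\, Y_k\in S_{D+1}$ are shared by all rows. Each of the $l$ rows needs
one further product, with values in $S_D$. Hence
\[ \Rank\mm{l,m,s_D}\leq m\,s_{D+1}+l\,s_D . \]

Given $n$, take the smallest $D\geq1$ with $s_D\geq n$. Since $s_D$ is a
polynomial in $D$ of degree $lm-1$, both $s_D$ and $s_{D+1}$ are equal to
$n+O_{l,m}\big(n^{1-1/(lm-1)}\big)$. Padding $Y$ with zero columns completes the
proof of Theorem~\ref{theo:long}. \qed

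\section{Outlook}

We have not determined the rank of $3\times3$ matrix multiplication: the values
$21$, $22$ and $23$ remain possible. For $r=21$, Proposition~\ref{prop:count}
gives no information. This value is of special interest. Since
$\log_321<\log_27<\log_322$, it is the only one left for which a recursion based
on $3\times3$ matrices would beat Strassen's algorithm.

Our lower bounds use the exact vanishing of $T$ on certain subspaces, so they
do not apply to border rank. For large square matrices they are weaker than the
bound $\Rank\mm{n,n,n}\geq3n^2-o(n^2)$ of Landsberg \cite{Landsberg2014}.
For long matrices, two natural questions remain.

\begin{problem}
Over an infinite field, the limit of $\Rank\mm{2,3,n}/n$ lies between $24/5$ and
$5$. Over $\C$, the limit of $\BRank\mm{m,m,n}/n$ lies between $2m-1$ and $2m$.
Determine these limits.
\end{problem}

\end{document}
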